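\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cI}{{\cal I}}
\DeclareMathOperator{\Var}{Var}

\title{Tightness of the Maximum of the Characteristic Polynomial\\ in Ginibre Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the centred logarithm of the characteristic polynomial of the $N\times N$ complex Ginibre matrix. We prove that its maximum is $\frac1{\sqrt2}(\log N-\frac34\log\log N)$ up to a tight error. This establishes the second order term and the tightness in the planar analogue of the Fyodorov-Hiary-Keating conjecture. The maximum may be taken over the whole plane or over any open part of the bulk. The result persists when a point charge of order $N$ opens a hole in the droplet, even when the hole touches the outer boundary in a merging singularity. The proof combines a screening estimate with a conditional form of Kostlan's theorem.
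\end{abstract}

\section{Introduction and Main Results}

Let $\dd A$ be the area measure divided by $\pi$. The Ginibre ensemble with a point charge consists of $N$ points in $\CC$ with joint law
\begin{equation}\label{model}
\frac1{Z_N}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^N|z_j-a|^{2M}\ee^{-|z_j|^2}\dd A(z_j),
\end{equation}
where $M\ge0$ is an integer and $a\ge0$. For $M=0$ these are the eigenvalues of $\sqrt N\,{\sf G}_N$, where ${\sf G}_N$ has independent centred complex Gaussian entries of variance $1/N$ \cite{Gin}. For $M>0$ it is the normal matrix model studied in \cite{BBLM,KLY}.

A basic question about such a gas is how large its electric potential can be. For the Ginibre matrix the centred potential is
\begin{equation}\label{field}
\log|\det({\sf G}_N-z)|-N\varphi(z),\qquad
\varphi(z):=\begin{cases}\frac12(|z|^2-1),&|z|\le1,\\ \log|z|,&|z|>1.\end{cases}
\end{equation}
As a random distribution in the unit disc it converges to a Gaussian free field \cite{RV}. The maxima of logarithmically correlated fields are expected to behave like that of branching Brownian motion \cite{Bra}, with a universal $\log\log$ correction and fluctuations of order one. For the discrete Gaussian free field see \cite{BZ}.

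Fyodorov, Hiary and Keating \cite{FHK} conjectured this behaviour for random unitary matrices and for the Riemann zeta function. For unitary matrices the leading term was obtained in \cite{ABB}, the second term in \cite{PZ1}, tightness in \cite{CMN}, and convergence in law in \cite{PZ2}. For the zeta function, tightness was proved in \cite{ABR}.

Less is known in the plane. Lambert \cite{Lam} proved that the maximum of \eqref{field} over a disc of radius less than one is $(\frac1{\sqrt2}+o(1))\log N$, and conjectured that the next term is $-\frac3{4\sqrt2}\log\log N$, with a remainder converging in law. The leading term has since been found for Coulomb gases at all temperatures \cite{LLZ,Pei} and for matrices with i.i.d.\ entries \cite{CL1}. Moments of the characteristic polynomial are studied in \cite{WW,DS,BDHK}, and the associated multiplicative chaos in \cite{BDHK,CL2} and, at criticality, in \cite{CFG}. To our knowledge, neither the second term nor tightness has been established for any of these planar ensembles.

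In this paper we prove both for the Ginibre matrix.

\begin{thm}\label{thm1}
Let ${\cal D}\subset\CC$ contain a nonempty open subset of the unit disc. Then the sequence
\[
\sup_{z\in{\cal D}}\Big(\log|\det({\sf G}_N-z)|-N\varphi(z)\Big)-\frac1{\sqrt2}\Big(\log N-\frac34\log\log N\Big),\qquad N\ge3,
\]
is tight. In particular one may take ${\cal D}=\CC$.
\end{thm}

We obtain this from a statement about \eqref{model}. Put $L:=N+M$. Throughout we assume that either $M=a=0$, or
\begin{equation}\label{assume}
M/N\ \text{converges to a limit in }(0,\infty),\qquad a+\sqrt M\le\sqrt L.
\end{equation}
The droplet is then $\cS:=\{|z|\le\sqrt L\}\setminus D(a,\sqrt M)$, where $D(a,r)$ is the open disc. Equality in \eqref{assume} is the merging singularity of \cite{KLY}. Define
\[
\Psi_N(z):=\sum_{j=1}^N\log|z-z_j|^2-\int_\cS\log|z-w|^2\dd A(w),\qquad
m_N:=\sqrt2\log N-\frac3{2\sqrt2}\log\log N.
\]

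\begin{thm}\label{thm2}
{\rm(a)} There is a constant $C$ such that, for all large $N$ and all $y\ge0$,
\[
\PP\Big(\sup_\CC\Psi_N\ge m_N+y\Big)\le C\ee^{-y/2}.
\]
{\rm(b)} Let $\delta>0$ and let $D_N\subset\cS$ be discs of radius $\delta\sqrt N$. Then
\[
\lim_{y\to\infty}\limsup_{N\to\infty}\PP\Big(\sup_{D_N}\Psi_N\le m_N-y\Big)=0.
\]
\end{thm}

For $M=0$ the field \eqref{field} equals $\frac12\Psi_N(\sqrt Nz)$, so Theorem \ref{thm1} follows.

\begin{remark}{\bf The Method:}
Point charges enter the proof even when $M=0$. Weighting the law by $\ee^{\Psi_N(z)}$ inserts a unit charge at $z$. Conditioning on the moduli of the points outside an annulus leaves inside it a process which we compare with an ensemble carrying a large central charge.

For $M>0$ we prove Lemma \ref{LUE} by the device of Kr\"uger, Lee and Yang \cite{KLY}, which builds on \cite{BLY}: a derivative of the pre-kernel has finite rank, and can be integrated starting from a region where the kernel vanishes. Here a rank one identity suffices, and no Riemann-Hilbert analysis is needed. Gamma tail bounds, together with this lemma when $M>0$, show that the charge and the boundary are screened up to Gaussian errors.

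Screening transfers the problem to the infinite Ginibre field, where Kostlan's theorem \cite{Kos} provides a random walk around every point. We then follow the barrier method of \cite{Bra,BZ}. Two steps are specific to this setting. The first is a convolution identity that replaces chaining in the upper bound. The second is Lemma \ref{cond}, which decouples two high points down to distances of order one.
\end{remark}

\begin{remark}{\bf What Remains Open:}
We do not prove that the sequence in Theorem \ref{thm1} converges in law. The tail in Theorem \ref{thm2}(a) is not expected to be optimal; the predicted order is $y\ee^{-\sqrt2y}$.
\end{remark}

{\bf Structure of the rest of the paper:} Section \ref{s2} derives screening from the Christoffel-Darboux identity (C-D identity) and proves the conditional form of Kostlan's theorem. Section \ref{s3} contains the one-point estimates. Parts (a) and (b) of Theorem \ref{thm2} are proved in Sections \ref{s4} and \ref{s5}. Appendix \ref{app} proves a ballot lemma. The letters $c,C$ denote positive constants which may change from line to line, and $N$ is always large.

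\section{The C-D Identity, Screening and Norming Constants}\label{s2}

In this section we compare \eqref{model} with the infinite Ginibre field. Subsection \ref{s21} recalls facts about determinantal processes, Subsection \ref{s22} integrates the C-D identity, and Subsection \ref{s23} treats conditioning on moduli.

\subsection{Subspaces of the Fock space}\label{s21}

Let ${\cal F}$ be the space of entire functions in $L^2(\ee^{-|z|^2}\dd A)$, and let $k_z(w):=\ee^{w\bar z-|z|^2/2}$. A closed subspace $\cH\subset{\cal F}$ defines a determinantal process $\cX_\cH$, whose kernel is the projection of $L^2(\dd A)$ onto $\ee^{-|z|^2/2}\cH$. Its intensity is
\[
R_\cH(z)=1-{\rm dist}(k_z,\cH)^2.
\]
The unitary maps $F\mapsto k_wF(\cdot-w)$ translate these processes. In particular the \emph{Ginibre field} $\cX:=\cX_{\cal F}$ is translation invariant.

Let ${\cal P}_N$ be the polynomials of degree less than $N$. The ensemble \eqref{model} is the process $\cX_N$ of $\cH_N:=(z-a)^M{\cal P}_N$, with intensity $R_N$. We write $R_{N+1}$ for the intensity of $\cH_{N+1}:=(z-a)^M{\cal P}_{N+1}$, with the same $a$ and $M$.

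An event or function is \emph{increasing} if it can only increase when points are added. The following theorem is proved in \cite{Gol,Gho,Lyo}.

\begin{thm}\label{dpp}
Consider determinantal processes whose kernels are locally trace class positive contractions.
\begin{enumerate}
\item[\rm(i)] If $K_1\le K_2$ as operators, the two processes can be coupled so that the first is contained in the second.
\item[\rm(ii)] Increasing events that depend on disjoint Borel sets are negatively correlated.
\end{enumerate}
\end{thm}

By (i) we can arrange $\cX_\cH\subset\cX$. Counting the extra points gives
\begin{equation}\label{couple}
\PP(\cX_\cH\cap U\ne\cX\cap U)\le\int_U(1-R_\cH)\,\dd A.
\end{equation}

\subsection{Integrating the C-D identity}\label{s22}

Let $\Gamma_1,\Gamma_2,\dots$ be independent, with $\Gamma_j$ of density $t^{j-1}\ee^{-t}/(j-1)!$. Put $\cK_L(t):=\ee^{-t}\sum_{j<L}t^j/j!$. In the terminology of \cite{KLY}, $\cK_L(z\bar\zeta)$ is the pre-kernel of ${\cal P}_L$, and its C-D identity is
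\begin{equation}\label{CD}
\overline\partial_\zeta\,\cK_L(z\bar\zeta)=-\frac{z^L\bar\zeta^{L-1}}{(L-1)!}\,\ee^{-z\bar\zeta}.
\end{equation}
Integration from infinity gives $\cK_L(t)=\PP(\Gamma_L>t)$. Chernoff's bound and $\log s\le2(\sqrt s-1)$ then give
\begin{equation}\label{gauss}
1-\cK_L(t)\le\ee^{-(\sqrt L-\sqrt t)^2}\quad(t\le L),\qquad
\cK_L(t)\le\ee^{-(\sqrt t-\sqrt L)^2}\quad(t\ge L).
\end{equation}

Let $E$ be the orthogonal complement of the functions vanishing to order $M$ at $a$. Let $\Pi$ and $P$ be the projections onto $E$ and ${\cal P}_L$. Then $\cH_N={\cal P}_L\cap E^\perp$, so we need the angle between $E$ and ${\cal P}_L^\perp$. The next formula is equivalent to a known duality for moments of the characteristic polynomial \cite{NK,DS}. We derive it from \eqref{CD}.

\begin{lemma}\label{LUE}
Let $M\ge1$ and ${\sf T}:=\Pi P|_E$. Then $\det{\sf T}=\PP(\lambda_{\min}>a^2)$, where $\lambda_{\min}$ is the smallest eigenvalue of $HH^*$ and $H$ is an $M\times L$ matrix of independent standard complex Gaussians.
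\end{lemma}

\begin{proof}
For $a=0$ both sides equal one, so let $a>0$. The functions $f_j(z):=(z-a)^j\ee^{az-a^2/2}/\sqrt{j!}$ with $0\le j<M$ form an orthonormal basis of $E$, and
\[
\sum_{j\ge0}f_j(z)\frac{y^j}{\sqrt{j!}}=\ee^{(a+y)z-ay-a^2/2}.
\]
Hence the matrix of ${\sf T}$ is ${\sf A}(a)$, where
\[
{\sf A}_{jk}(b):=\sqrt{j!\,k!}\;[x^jy^k]\;\ee^{xy}\cK_L\big((a+x)(b+y)\big),\qquad0\le j,k<M,
\]
and $[x^jy^k]$ extracts a Taylor coefficient. By \eqref{CD},
\[
\partial_b\Big(\ee^{xy}\cK_L\big((a+x)(b+y)\big)\Big)
=-\frac{\ee^{-ab}}{(L-1)!}\Big((a+x)^L\ee^{-bx}\Big)\Big((b+y)^{L-1}\ee^{-ay}\Big).
\]
Therefore ${\sf A}_{jk}'(b)=-p_j(b)q_k(b)b^N\ee^{-ab}$, with polynomials $p_j,q_k$ of degree less than $M$.

Each entry of ${\sf A}(b)$ is a polynomial in $b$ times $\ee^{-ab}$, so it vanishes at $b=+\infty$. Integrating from there and using Andr\'eief's identity, we get
\[
\det{\sf A}(b)={\rm const}\cdot\int_{(b,\infty)^M}\prod_{i<j}(s_i-s_j)^2\prod_is_i^N\ee^{-as_i}\dd s_i.
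\]
Since $\cK_L(t)=1+{\cal O}(t^L)$, the matrix ${\sf A}(0)$ is the identity, and this fixes the constant. Put $b=a$ and $\lambda_i=as_i$. The integrand becomes the joint density of the eigenvalues of $HH^*$.
\end{proof}

If $M\to\infty$ and $\limsup M/L<1$, then $(\sqrt L-\sqrt M)^2-\lambda_{\min}$, divided by a positive deterministic scale, converges in law to the Tracy-Widom distribution $F_2$ \cite{FS}. As $F_2(0)>0$, assumption \eqref{assume} gives $\det{\sf T}\ge c$. The eigenvalues of ${\sf T}$ lie in $[0,1]$, so
\begin{equation}\label{angle}
\|{\sf T}^{-1}\|\le C.
\end{equation}

Let $d(z):={\rm dist}(z,\CC\setminus\cS)$, and define on all of $\CC$
\[
\Phi(z):=\sum_{j=1}^N\log|z-z_j|^2+M\log|z-a|^2-|z|^2-L\log L+L.
\]
By Newton's theorem, $\Phi=\Psi_N$ on $\cS$. Off $\cS$ the function $\Psi_N$ is subharmonic, also at infinity. Hence
\begin{equation}\label{maxp}
\sup_\CC\Psi_N=\sup_\cS\Phi.
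\end{equation}

\begin{prop}\label{screen}
For all $z\in\CC$,
\begin{equation}\label{scr}
1-R_N(z)\le C\ee^{-d(z)^2},\qquad c\sqrt N\,R_N(z)\le\EE\,\ee^{\Phi(z)}\le C\sqrt N.
\end{equation}
\end{prop}

\begin{proof}
If $M=0$, terms containing $\Pi$ are absent below. The function $F:=Pk_z-P{\sf T}^{-1}\Pi Pk_z$ lies in $\cH_N$. By \eqref{angle},
\[
\|k_z-F\|^2\le C\big(\|(1-P)k_z\|^2+\|\Pi k_z\|^2\big)=C\big(1-\cK_L(|z|^2)+\cK_M(|z-a|^2)\big).
\]
For $z\in\cS$ the first bound now follows from \eqref{gauss}. For $z\notin\cS$ it is trivial.

The norming constant $h_N$ is the least squared norm of a monic polynomial of degree $L$ in $\cH_{N+1}$. Clearly $h_N\ge\|z^L\|^2=L!$. The competitor $z^L-P{\sf T}^{-1}\Pi z^L$ shows that $h_N\le C\,L!$. Since $Z_{N+1}=(N+1)h_NZ_N$, the definition of the intensity gives
\[
\EE\,\ee^{\Phi(z)}=h_N\,\ee^LL^{-L}R_{N+1}(z).
\]
Use Stirling's formula and $R_N\le R_{N+1}\le1$.
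\end{proof}

Combining \eqref{couple} and \eqref{scr}, we fix a coupling in which the event
\begin{equation}\label{E0}
\cE_0:=\big\{\cX_N\text{ and }\cX\text{ agree on }\{d\ge\log N\}\big\}\quad\text{satisfies}\quad\PP(\cE_0^c)\le CN\ee^{-\log^2N}.
\end{equation}

\subsection{Conditioning on moduli}\label{s23}

Let $\phi_j(z):=z^{j-1}\ee^{-|z|^2/2}/\sqrt{(j-1)!}$ for $j\ge1$. Kostlan's theorem \cite{Kos,HKPV} concerns the process given by the projection onto the span of any subfamily of the $\phi_j$. It states that the set of its squared moduli has the law of the set of the corresponding $\Gamma_j$. We call $j$ a \emph{label}. The following refinement also keeps track of the angles inside an annulus.

\begin{lemma}\label{cond}
Let $J\subset(0,\infty)$ be a compact interval, ${\mathbb A}:=\{|z|^2\in J\}$ and $I:=\{j:\Gamma_j\in J\}$. Let ${\cal G}$ be the $\sigma$-field generated by $I$ and $(\Gamma_j)_{j\notin I}$. Given ${\cal G}$, let ${\cal Y}$ be the determinantal process of the projection onto the span of $\{1_{\mathbb A}\phi_j\}_{j\in I}$. Then
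\[
\big(\{\Gamma_j\}_{j\notin I},\ {\cal Y}\big)\ \overset{\rm law}=\ \big(\{|x|^2:x\in\cX\setminus{\mathbb A}\},\ \cX\cap{\mathbb A}\big).
\]
Moreover, given ${\cal G}$, the set of squared moduli of ${\cal Y}$ has the law of $\{\Gamma_j\}_{j\in I}$.
\end{lemma}

\begin{proof}
Let $\chi:\CC\to[0,1]$ be radial outside ${\mathbb A}$ and equal to one outside a compact set. For the process of $\phi_1,\dots,\phi_m$, Andr\'eief's identity gives $\EE\prod_x\chi(x)=\det({\sf B}+{\sf D})$. Here ${\sf B}_{ij}=\int_{\mathbb A}\chi\phi_i\bar\phi_j\,\dd A$, and ${\sf D}$ is diagonal with ${\sf D}_j=\EE[\chi(\sqrt{\Gamma_j});\Gamma_j\notin J]$. Expanding in principal minors,
\[
\det({\sf B}+{\sf D})=\sum_{I\subset\{1,\dots,m\}}\det{\sf B}_I\prod_{j\notin I}{\sf D}_j.
\]
The functions $1_{\mathbb A}\phi_j$ are orthogonal, with squared norms $\PP(\Gamma_j\in J)$. Thus $\det{\sf B}_I$ equals $\prod_{j\in I}\PP(\Gamma_j\in J)$ times the expectation of $\prod_{x\in{\cal Y}}\chi(x)$ given $I$.

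Letting $m\to\infty$ identifies the generating functionals of the two pairs. If $\chi$ is radial everywhere, then ${\sf B}$ is diagonal, which gives the last assertion.
\end{proof}

\section{One-Point Estimates}\label{s3}

In this section we split $\Phi$ into a local and a coarse part. We bound the local part by a random walk, and the coarse part by inserting a unit charge.

\subsection{Local and coarse fields}

Put $r_i:=8^i$, $T_i:=r_i^2$ and $\kappa:=\log64$. For $i\ge1$ let $\eta_i$ be the uniform probability measure on $\{r_i/3\le|v|\le r_i/2\}$. Its density is at most $8/T_i$. Let $\rho_0:=\delta_0$ and $\rho_i:=\rho_{i-1}*\eta_i$. For $i\ge1$ the measure $\rho_i$ is rotation invariant and supported in $\{4T_{i-1}<|v|^2<T_i/3\}$. Define
\[
u_i(t):=\int\log\max(t,|v|^2)\,\dd\rho_i(v),\qquad\mu_i:=\int|v|^2\dd\rho_i(v)=\int_0^\infty(u_i-u_0)\,\dd t.
\]
The derivative of $u_i$ with respect to $\log t$ is $\rho_i(|v|^2\le t)$. Hence $u_{i-1}-u_i$ is nonpositive and nondecreasing. It vanishes for $t\ge T_i/3$, and if $i\ge2$ it is constant for $t\le4T_{i-2}$.

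The \emph{local} and \emph{coarse} fields are
\[
Y_i(z):=\mu_i-\sum_{x\in\cX}(u_i-u_0)(|x-z|^2),\qquad X_i:=\Phi*\rho_i.
\]
The field $Y_i(z)$ is centred, is at most $\mu_i$, and is a decreasing function of the configuration in $D(z,r_i)$. Write $Y_i^N$ for the same expression evaluated on $\cX_N$. By Newton's theorem and the subharmonicity of $\Phi+|z|^2$,
\begin{equation}\label{split}
\Phi(z)=X_i(z)+Y_i^N(z)\quad\text{if }d(z)\ge r_i,\qquad\Phi\le X_1+\mu_1\quad\text{on }\CC.
\end{equation}
The convolution identity mentioned in the introduction is
\begin{equation}\label{conv}
X_i=X_{i-1}*\eta_i.
\end{equation}

\subsection{The random walk}

Fix $k\ge0$ and put $j^*:=\max(j,T_{k-1})$. Call $f$ \emph{admissible} if $|f(t)-f(t')|\le|\log(t/t')|$ and, in case $k\ge1$, $f$ is constant on $(0,4T_{k-1}]$. A bar over a random variable denotes subtraction of its $\PP$-mean.

\begin{lemma}\label{cum}
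Let $f$ and $g$ be admissible, $g$ nondecreasing, and $\theta\in[0,2]$. Let $\EE_\theta$ refer to the law of $\Gamma_j$ reweighted by $\ee^{\theta g(\Gamma_j)}$, and put $\sigma_j^2:=\Var g(\Gamma_j)$. Then
\[
\EE_\theta\exp\Big(\tfrac12\sqrt{j^*}\,|f(\Gamma_j)-f(j^*)|\Big)\le C,\qquad\EE_\theta\overline{f(\Gamma_j)}={\cal O}(1/j^*),\qquad\sigma_j^2={\cal O}(1/j^*).
\]
Up to errors ${\cal O}((j^*)^{-3/2})$, the quantities $\log\EE\,\ee^{\theta\overline{g(\Gamma_j)}}$, $\EE_\theta\overline{g(\Gamma_j)}$ and $\Var_\theta g(\Gamma_j)$ equal $\theta^2\sigma_j^2/2$, $\theta\sigma_j^2$ and $\sigma_j^2$ respectively.
\end{lemma}

\begin{proof}
By Stirling's formula, $\EE(\Gamma_j/j)^s$ is bounded for $-\sqrt j/2\le s\le\sqrt j/2+2$. Since $g$ is nondecreasing, the reweighting density is at most $C\max(1,\Gamma_j/j^*)^2$. This proves the first bound if $j=j^*$. If $j<j^*$, then $|f(\Gamma_j)-f(j^*)|\le\log_+(\Gamma_j/j^*)$ and $\Gamma_j$ is stochastically smaller than $\Gamma_{j^*}$, so the bound holds again.

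The remaining claims follow by differentiating in $\theta$. The derivative of $\EE_\theta f$ is the covariance of $f$ and $g$, and that of $\Var_\theta g$ is the third central moment of $g$.
\end{proof}

Let $l>k$, and let $\cI$ be the set $\{k+1,\dots,l\}$ with at most four elements deleted. For $k<i\le l$ put
\begin{equation}\label{Vi}
V_i:=\sum_{s\in\cI,\,s\le i}\big(Y_s(0)-Y_{s-1}(0)\big),\qquad g_i:=\sum_{s\in\cI,\,s\le i}(u_{s-1}-u_s),\qquad g:=g_l.
\end{equation}
The functions $g_i$ and $g-g_i$ are admissible and nondecreasing. By Kostlan's theorem we may write $V_i=\sum_j\overline{g_i(\Gamma_j)}$.

Group the labels into blocks $B_{k+1}:=[1,T_{k+1}]$ and $B_i:=(T_{i-1},T_i]$ for $i>k+1$. Define
\[
\xi_i:=\sum_{j\in B_i}\overline{g(\Gamma_j)},\qquad\zeta_i:=\sum_{j\in B_i}\overline{(g_i-g)(\Gamma_j)},\qquad W_i:=\xi_{k+1}+\dots+\xi_i.
\]
Note that $\zeta_l=0$. Let $\QQ_\theta$ be the law $\PP$ reweighted by $\ee^{\theta W_l}$.

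\begin{lemma}\label{walk}
{\rm(i)} We have $V_i\le W_i+\zeta_i+C$. If $\Gamma_j\le2j$ for all $j\le T_l$ and $\Gamma_j\ge j/2$ for all $j$, then $|V_i-W_i-\zeta_i|\le C$.

{\rm(ii)} For $\theta\in[0,2]$ we have $\log\EE\,\ee^{\theta W_l}=\frac12\theta^2\kappa(l-k)+{\cal O}(1)$. Under $\QQ_\theta$ the pairs $(\xi_i,\zeta_i)$ are independent, $\ee^{c(|\xi_i|+|\zeta_i|)}$ has bounded mean, and
\[
\EE_{\QQ_\theta}W_i=\theta\kappa(i-k)+{\cal O}(1),\qquad\Var_{\QQ_\theta}(W_{i'}-W_i)=\kappa(i'-i)+{\cal O}(1)\quad(i<i').
\]
\end{lemma}

\begin{proof}
(i) We have $W_i+\zeta_i-V_i=e_i-\EE e_i$, where
\[
e_i:=\sum_{j\le T_{i-1}}\big((g-g_i)(\Gamma_j)-(g-g_i)(0)\big)+\sum_{j>T_i}|g_i(\Gamma_j)|,
\]
and the first sum is omitted for $i=k+1$. The function $g-g_i$ is nondecreasing and is constant on $(0,4T_{i-1}]$, while $g_i=0$ on $[T_i/3,\infty)$. Hence
\[
0\le e_i\le\sum_{j\le T_{i-1}}\log_+\frac{\Gamma_j}{4T_{i-1}}+\sum_{j>T_i}\log_+\frac{T_i}{3\Gamma_j}.
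\]
The right side has bounded mean by \eqref{gauss}, and it vanishes under the stated conditions.

(ii) In each block, $\sum1/j^*\le C$ and $\sum(j^*)^{-3/2}\le CT_i^{-1/2}$. So Lemma \ref{cum} gives the exponential moments, and reduces the other claims to computing $\sum_{j\in B_i}\sigma_j^2$.

Suppose that $i>k+1$ and $i,i+1\in\cI$. Then $g(t)-\log t$ is constant on $[T_{i-1}/3,4T_i]$. For $j\in B_i$ it follows that $\sigma_j^2=\psi'(j)+{\cal O}(\ee^{-cj})$, where $\psi$ is the digamma function. The sum over $B_i$ is then $\kappa+{\cal O}(1/T_i)$. There are at most ten other blocks, and each contributes ${\cal O}(1)$.
\end{proof}

The next lemma is of a standard type. Since our steps are not identically distributed, we prove it in Appendix \ref{app}.

\begin{lemma}\label{ballot}
Let $(\xi_i,\zeta_i)$, $1\le i\le n$, be independent pairs with $\EE\xi_i=0$, and let $S_i:=\xi_1+\dots+\xi_i$. Assume that, for some $\Lambda\ge1$ and all $i<i'$,
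\[
\EE\,\ee^{(|\xi_i|+|\zeta_i|)/\Lambda}\le\Lambda,\qquad\Var(S_{i'}-S_i)\ge(i'-i)/\Lambda-\Lambda.
\]
Put $\beta_i:=\min(i,n-i)^{1/4}$. The following hold with constants depending only on $\Lambda$.

{\rm(a)} For $x\ge0$ and $h\ge-x$,
\[
\PP\big(S_i+\zeta_i\ge-x-\beta_i\text{ for }2\le i\le n,\ S_n\in[h,h+1]\big)\le C(1+x)(1+x+h)\,n^{-3/2}.
\]
{\rm(b)} For large $n$, $\ \PP\big(S_i\ge2\beta_i-C\text{ for }1\le i\le n,\ |S_n|\le C\big)\ge c\,n^{-3/2}$.
\end{lemma}

From now on $n$ is a large integer, and
\[
\beta_i:=\min(i,n-i)^{1/4},\qquad\gamma=\gamma_n:=\sqrt2-\frac{3\log n}{2\sqrt2\,\kappa n}\ \ge1.41.
\]
If $T_n\asymp N$, then $\gamma\kappa n=m_N+{\cal O}(1)$. For $1\le t\le n$ we have $\ee^{-\gamma^2\kappa t/2}\asymp\ee^{-\kappa t}n^{3t/(2n)}$, and $n^{t/n}\le1+t$ by convexity. Hence
\begin{equation}\label{gam}
\ee^{-\gamma^2\kappa t/2}\,t^{-3/2}\le C\ee^{-\kappa t},\qquad\ee^{-\gamma^2\kappa n/2}\,n^{-3/2}\ge c/T_n.
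\end{equation}

\begin{prop}\label{barrier}
Let $0\le k<l\le n$, $x\ge0$ and $v\ge-x$, and let $V_i$ be as in \eqref{Vi}. The probability that
\[
V_i\ge\gamma\kappa(i-k)-x-\min(i-k,l-i)^{1/4}\quad\text{for }k+2\le i\le l,\qquad V_l\ge\gamma\kappa(l-k)+v,
\]
is at most $C(1+x)(1+x+v)\,\ee^{-\gamma v}\,T_k/T_l$.
\end{prop}

\begin{proof}
Let $S_i$ be $W_i$ minus its $\QQ_\gamma$-mean. By Lemma \ref{walk}, the event implies
\[
S_i+\zeta_i\ge-x-C-\min(i-k,l-i)^{1/4}\quad(k+2\le i\le l),\qquad S_l\ge v-C.
\]
The same lemma gives
\begin{equation}\label{RN}
\dd\PP/\dd\QQ_\gamma\asymp\ee^{-\gamma^2\kappa(l-k)/2}\,\ee^{-\gamma S_l}.
\end{equation}
Split the range of $S_l$ into unit intervals and apply Lemma \ref{ballot}(a) under $\QQ_\gamma$ to each. Sum the resulting series and use \eqref{gam}.
\end{proof}

\subsection{The coarse field}

\begin{prop}\label{coarse}
Let $k\ge1$. If $d(z)\ge r_k$, then
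\begin{equation}\label{cup}
\EE\,\ee^{X_k(z)}\le C(N/T_k)^{1/2}.
\end{equation}
If $d(z)\ge2r_k$ and $k\ge C$, then $\EE X_k(z)\ge-C-\log(N/T_k)$.
\end{prop}

\begin{proof}
Let $\EE^z$ refer to the law of $\cX_N$ reweighted by $\ee^{\Phi(z)}$. This is the process of the subspace $(\cdot-z)\cH_N$. By \eqref{split},
\[
\EE\,\ee^{X_k(z)}=\EE\,\ee^{\Phi(z)}\cdot\EE^z\ee^{-Y_k^N(z)}.
\]
The function $\ee^{-Y_k^N(z)}$ is increasing. By Theorem \ref{dpp}(i), the last factor is at most its value for the subspace $\{F\in{\cal F}:F(z)=0\}$. After a translation, this subspace has the labels $j\ge2$. So the last factor is at most
\[
\ee^{-\mu_k}\prod_{j\ge2}\EE\,\frac{\ee^{u_k(\Gamma_j)}}{\Gamma_j}=\ee^{-\mu_k}\prod_{j\ge1}\frac{\EE\,\ee^{u_k(\Gamma_j)}}j.
\]
For $j>T_k$ the factors on the right are at most $1+C\ee^{-cj}$. For the others apply Lemma \ref{cum} with $g=u_k$. Since $\sum_j\EE(u_k-u_0)(\Gamma_j)=\mu_k$ and all terms of this sum are nonnegative,
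\[
\sum_{j\le T_k}\log\frac{\EE\,\ee^{u_k(\Gamma_j)}}j\le\mu_k+\sum_{j\le T_k}(\psi(j)-\log j)+C\le\mu_k-\tfrac12\log T_k+C.
\]
Together with \eqref{scr} this proves \eqref{cup}.

Now let $d(z)\ge2r_k$. Lemma \ref{walk} with $\theta=1$ gives $\EE\,\ee^{Y_k(z)}\le CT_k^{1/2}$. Using \eqref{couple}, \eqref{scr} and $Y_k^N\le\mu_k\le T_k/3$, we obtain
\[
\EE\,\ee^{Y_k^N(z)}\le CT_k^{1/2}+C\ee^{T_k/3}\,T_k\ee^{-T_k}\le CT_k^{1/2}.
\]
For $k\ge C$ we have $R_N(z)\ge\frac12$. Hence $\EE^z\ee^{-X_k(z)}=\EE\,\ee^{Y_k^N(z)}/\EE\,\ee^{\Phi(z)}\le C$, and Jensen's inequality gives $\EE^zX_k(z)\ge-C$.

Both $\cH_N$ and $(\cdot-z)\cH_N$ have codimension one in $\cH_{N+1}$. Let $F_1$ and $F_2$ be unit vectors in their respective complements. Then
\[
\EE X_k(z)-\EE^zX_k(z)=\int u_k(|x-z|^2)\big(|F_2(x)|^2-|F_1(x)|^2\big)\ee^{-|x|^2}\dd A(x).
\]
We have $\log T_{k-1}\le u_k(t)\le\log(t+T_k)$. Also $\|xF_1\|^2\le L+1$, because $\deg F_1\le L$. By Jensen's inequality the integral is at least $\log T_{k-1}-\log(CN)$.
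\end{proof}

\section{The First Crossing: Proof of Theorem \ref{thm2}(a)}\label{s4}

In this section we follow $X_k$ from large to small scales and bound the probability that it crosses a barrier. Choose $n$ with $T_{n-1}<L\le T_n$, and let $y\ge0$. For $k\ge1$ define
\[
\Omega_k:=\{z:d(z)\ge2r_k+\log N\},\qquad\Sigma_k:=\Omega_k\setminus\Omega_{k+2}.
\]
Then $\Omega_k$ is empty for $k\ge n$. The $r_k$-neighbourhood of $\Sigma_k$ has area at most $Cr_k\sqrt N$, since it is covered by two annuli of width $Cr_k$ and radius at most $C\sqrt N$.

\subsection{The boundary layers}

By \eqref{conv} and Jensen's inequality,
\[
\ee^{X_k(z)}\le\frac8{T_k}\int_{D(z,r_k)}\ee^{X_{k-1}}\dd A.
\]
Apply \eqref{cup} to the integrand, or \eqref{scr} if $k=1$. This gives
\begin{equation}\label{sups}
\EE\sup_{\Sigma_k}\ee^{X_k}\le C\ee^{\kappa(n-k)},\qquad\EE\sup_{\cS\setminus\Omega_1}\ee^{X_1}\le CN\log N,\qquad\EE\sup_\cS\ee^{X_1}\le CN^{3/2}.
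\end{equation}
Let $\cE_1$ be the event that
\[
X_k\le y+1.01\,\kappa(n-k)\ \text{ on }\Sigma_k\text{ for all }1\le k<n,\qquad X_1\le y+1.01\,\kappa n\ \text{ on }\cS\setminus\Omega_1.
\]
Markov's inequality gives $\PP(\cE_1^c)\le C\ee^{-y}$.

\subsection{The barrier}

Put $b_k:=2y+\gamma\kappa(n-k)+\beta_k$. Let ${\cal C}_k$ be the event that $k$ is the largest index in $[1,n-1]$ with $\sup_{\Omega_k}X_k>b_k$. We claim that
\begin{equation}\label{cross}
\PP(\cE_0\cap\cE_1\cap{\cal C}_k)\le C\ee^{-y-\beta_k}.
\end{equation}

Assume that this event occurs. A point $z\in\Omega_k$ with $X_k(z)>b_k$ cannot lie in $\Sigma_k$. Thus $z\in\Omega_{k+2}$ and $D(z,r_k)\subset\Omega_{k+1}$. By \eqref{conv},
\begin{equation}\label{one}
1\le\frac8{T_k}\int_{\Omega_{k+1}}\big(X_{k-1}(w)-b_k+1\big)_+\dd A(w).
\end{equation}

Take $w\in\Omega_l\setminus\Omega_{l+1}$ with $k<l<n$, and suppose that $X_{k-1}(w)\ge b_k-1+h$ for some $h\ge0$. By the maximality of $k$, we have $X_i(w)\le b_i$ for $k<i\le l$. Since $w\in\Sigma_l$, we also have $X_l(w)\le y+1.01\kappa(n-l)$. By \eqref{split} and $\cE_0$,
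\[
V_i:=Y_i(w)-Y_{k-1}(w)=X_{k-1}(w)-X_i(w).
\]
The subadditivity of $t^{1/4}$ gives $\beta_i-\beta_k\le\min(i-k,l-i)^{1/4}+(n-l)^{1/4}$. Therefore $(V_i)$ satisfies the conditions of Proposition \ref{barrier}, with $k-1$ in place of $k$ and with
\[
x=(n-l)^{1/4}+1+\gamma\kappa,\qquad v=(\gamma-1.01)\kappa(n-l)+y+\beta_k+h-1-\gamma\kappa.
\]
The Ginibre field is translation invariant, and $\gamma(\gamma-1.01)\ge0.56$. So the probability of these conditions is at most
\[
C\,\frac{T_k}{T_l}\,\ee^{-0.55\kappa(n-l)}\,\ee^{-y-\beta_k-h}.
\]
Multiply \eqref{one} by the indicator of the event in \eqref{cross}, take expectations, and integrate in $h$. The area of $\Omega_l\setminus\Omega_{l+1}$ is at most $Cr_l\sqrt N\le CT_l\,\ee^{\kappa(n-l)/2}$. Hence
\[
\PP(\cE_0\cap\cE_1\cap{\cal C}_k)\le C\ee^{-y-\beta_k}\sum_{l<n}\ee^{-0.05\kappa(n-l)},
\]
which proves \eqref{cross}.

The sum $\sum_k\ee^{-\beta_k}$ is bounded uniformly in $n$. If $\cE_1$ occurs and no ${\cal C}_k$ does, then $X_1\le m_N+2y+C$ on $\cS$. By \eqref{maxp}, \eqref{E0} and \eqref{split},
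\[
\PP\Big(\sup_\CC\Psi_N\ge m_N+2y+C\Big)\le C\ee^{-y}+CN\ee^{-\log^2N}.
\]
This proves Theorem \ref{thm2}(a) for $y\le\log N$. For $y>\log N$, the last bound in \eqref{sups} gives the estimate $CN^{3/2}\ee^{-m_N-y}\le C\ee^{-y/2}$. \qed

\section{The Second Moment: Proof of Theorem \ref{thm2}(b)}\label{s5}

In this section we first show that the local field of $\cX$ reaches the right height with probability bounded below. We then use many disjoint discs to bring this probability close to one.

\begin{prop}\label{positive}
There are constants $K,p>0$ such that, for all large $n$,
\[
\PP\Big(\sup_{|z|\le r_{n-5}}Y_n(z)\ge\gamma_n\kappa n-K\Big)\ge p.
\]
\end{prop}

For the proof we define
\[
\cA_z:=\Big\{Y_i(z)\ge\gamma\kappa i+\beta_i-K\ \text{ and }\ Y_i(z)-Y_{i-1}(z)\le K+2\sqrt{\beta_i}\quad\text{for }1\le i\le n\Big\}.
\]

\subsection{The first moment}

\begin{lemma}\label{first}
If $K$ is a large enough constant, then $c/T_n\le\PP(\cA_0)\le C/T_n$.
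\end{lemma}

\begin{proof}
The upper bound is a case of Proposition \ref{barrier}. For the lower bound use Lemma \ref{walk} with $k=0$, $l=n$ and no deleted elements, so that $V_i=Y_i(0)$. Write $\QQ:=\QQ_\gamma$, and consider the independent events
\[
{\cal N}_i:=\big\{j/2\le\Gamma_j\le2j\text{ for all }j\in B_i\big\}\cap\big\{|\xi_i|+|\zeta_i|\le K_1+\sqrt{\beta_i}\big\}.
\]
The density of $\Gamma_j$ under $\QQ$, relative to $\PP$, is at most $C\max(1,\Gamma_j/j)^2$, and is at least $c$ on $[j/2,2j]$. So the first event has $\QQ$-probability at least $\max(c,1-C\ee^{-cT_i})$. By Lemma \ref{walk}(ii) we can fix $K_1$ such that
\[
\QQ({\cal N}_i)\ge\max\big(c,\,1-C\ee^{-c\sqrt{\beta_i}}\big).
\]
Let ${\cal N}$ be the intersection of ${\cal N}_1,\dots,{\cal N}_n$ and of the event that $\Gamma_j\ge j/2$ for all $j>T_n$. Then $\QQ({\cal N})\ge c$.

Under $\QQ(\cdot\,|\,{\cal N})$ the blocks are still independent and have bounded exponential moments. By the Cauchy-Schwarz inequality, the conditioning changes the mean and variance of $\xi_i$ by ${\cal O}(\ee^{-c\sqrt{\beta_i}})$. These errors have a bounded sum. Lemma \ref{ballot}(b) therefore gives
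\[
\QQ\big({\cal N},\ W_i\ge\gamma\kappa i+2\beta_i-C\text{ for all }i,\ |W_n-\gamma\kappa n|\le C\big)\ge c\,n^{-3/2}.
\]
On ${\cal N}$ we have $Y_i(0)=W_i+\zeta_i+{\cal O}(1)$ by Lemma \ref{walk}(i). As $\sqrt{\beta_i}\le\beta_i$, the event above is contained in $\cA_0$ when $K$ is large. Its $\PP$-probability is at least $c/T_n$ by \eqref{RN} and \eqref{gam}.
\end{proof}

We fix such a $K$.

\subsection{Decoupling two points}

\begin{lemma}\label{second}
If $2\le k\le n-5$ and $T_k\le|w|^2<T_{k+1}$, then
\[
\PP(\cA_0\cap\cA_w)\le\frac C{T_nT_k}\,\ee^{-\beta_k+C\sqrt{\beta_k}}.
\]
\end{lemma}

\begin{proof}
Let $J:=[T_{k-1}/2,\,2T_{k+2}]$, let ${\mathbb A}$ be the corresponding annulus, and let $I_0$ be the set of labels in $(T_{k-1},T_{k+2}]$. The event $\cA_w$ is contained in
\[
\cB_w:=\{Y_i(w)\ge\gamma\kappa i+\beta_i-K\text{ for }1\le i\le k-1\}.
\]
This is a decreasing event that depends only on the points in $D(w,r_{k-1})\subset{\mathbb A}$. By Proposition \ref{barrier},
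\begin{equation}\label{Bw}
\PP(\cB_w)\le C\ee^{-\beta_k}/T_k.
\end{equation}
Since $\cA_0$ depends only on moduli, we may evaluate $\PP(\cA_0\cap\cB_w)$ on the probability space of Lemma \ref{cond}.

\emph{Step 1: removing the annulus from $\cA_0$.} Define $V_i$ by \eqref{Vi} with $\cI=\{1,\dots,n\}\setminus\{k,k+1,k+2,k+3\}$. For $s\in\cI$ the function $u_{s-1}-u_s$ is constant on $J$. So $V_i$ depends on the points in ${\mathbb A}$ only through their number, and it is ${\cal G}$-measurable. On $\cA_0$ each deleted increment is at most $C(1+\sqrt{\beta_k})$. Hence
\[
\cA_0\subset\widetilde\cA:=\big\{V_i\ge\gamma\kappa i-C(1+\sqrt{\beta_k})\text{ for }1\le i\le n\big\}\in{\cal G}.
\]
By Proposition \ref{barrier},
\begin{equation}\label{At}
\PP(\widetilde\cA)\le C\ee^{C\sqrt{\beta_k}}/T_n.
\end{equation}

\emph{Step 2: screening.} Suppose that $I_0\subset I$. The conditional kernel of ${\cal Y}$ is
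\[
\sum_{j\in I}\frac{\phi_j(x)\overline{\phi_j(x')}}{\PP(\Gamma_j\in J)},\qquad x,x'\in{\mathbb A}.
\]
As an operator it dominates the restriction to ${\mathbb A}$ of $\sum_{j\in I_0}\phi_j(x)\overline{\phi_j(x')}$. The latter is the kernel of the ensemble \eqref{model} with $T_{k+2}-T_{k-1}$ points and a charge $T_{k-1}$ at the origin. Its intensity is
\[
\cK_{T_{k+2}}(|x|^2)-\cK_{T_{k-1}}(|x|^2),
\]
which by \eqref{gauss} is at least $1-2\ee^{-cT_k}$ on $D(w,r_{k-1})$. Since $\cB_w$ is decreasing, Theorem \ref{dpp}(i), \eqref{couple} and \eqref{Bw} give
\begin{equation}\label{Bc}
\PP(\cB_w\,|\,{\cal G})\le\PP(\cB_w)+CT_k\ee^{-cT_k}\le C\ee^{-\beta_k}/T_k\qquad\text{on }\{I_0\subset I\}.
\end{equation}

\emph{Step 3: misplaced labels.} By the last assertion of Lemma \ref{cond}, we may compute $\PP(\cA_0,\,I_0\not\subset I)$ with $Y_i(0)$ evaluated on the $\Gamma_j$. Fix $j\in I_0$ and replace $\Gamma_j$ by an independent copy $\Gamma_j'$. If $\Gamma_j'\ge j$, which has probability at least $c$, then each $Y_i(0)$ decreases by at most $\log_+(\Gamma_j/j)$. The new sequence is independent of $\Gamma_j$. Proposition \ref{barrier} with $x=-v=K+\log_+(\Gamma_j/j)$ gives
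\[
\PP(\cA_0\,|\,\Gamma_j)\le C(1+\Gamma_j/j)^3/T_n.
\]
If $j\notin I$, then $\Gamma_j\notin[j/2,2j]$. Summing over $j\in I_0$ and using \eqref{gauss}, we get
\begin{equation}\label{bad}
\PP(\cA_0,\,I_0\not\subset I)\le C\ee^{-cT_k}/T_n.
\end{equation}

Finally,
\[
\PP(\cA_0\cap\cB_w)\le\PP(\cA_0,\,I_0\not\subset I)+\EE\big[\PP(\cB_w\,|\,{\cal G});\ \widetilde\cA,\ I_0\subset I\big].
\]
Insert \eqref{At}, \eqref{Bc} and \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
Let $Z:=\int_{|z|\le r_{n-5}}1_{\cA_z}\dd A(z)$. Translation invariance and Lemma \ref{first} give $\EE Z\ge c$. For $|w|^2<T_2$ we use $\PP(\cA_0\cap\cA_w)\le C/T_n$, and otherwise Lemma \ref{second}. Then
\[
\EE Z^2\le T_{n-5}\int_{|w|\le2r_{n-5}}\PP(\cA_0\cap\cA_w)\,\dd A(w)\le C+C\sum_{k\le n}\ee^{-\beta_k+C\sqrt{\beta_k}}\le C.
\]
Hence $\PP(Z>0)\ge(\EE Z)^2/\EE Z^2\ge p$. On $\cA_z$ we have $Y_n(z)\ge\gamma\kappa n-K$.
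\end{proof}

\subsection{From positive to high probability}

Fix an integer $\ell$, large in terms of $\delta$, and choose $n$ with $T_n\le64^{-\ell}N<T_{n+1}$. Below, $C_\ell$ denotes constants that depend on $\ell$ but not on $N$. We have $\gamma_n\kappa n\ge m_N-C_\ell$.

Let $D'$ be the disc concentric with $D_N$ and of half the radius. It contains $q\ge c\,\delta^264^\ell$ disjoint discs $D(w_s,2r_n)$. The events
\[
\Big\{\sup_{|z-w_s|\le r_{n-5}}Y_n(z)<\gamma_n\kappa n-K\Big\},\qquad1\le s\le q,
\]
are increasing and depend on these disjoint discs. By Theorem \ref{dpp}(ii) and Proposition \ref{positive},
\[
\PP\Big(\sup_{D'}Y_n<m_N-C_\ell\Big)\le(1-p)^q.
\]

On $\cE_0$ we have $\Psi_N=X_n+Y_n$ in $D'$, so it remains to bound $X_n$ from below. Let $D''$ be the $r_n$-neighbourhood of $D'$. By \eqref{conv},
\[
\inf_{D'}X_n\ge-\frac8{T_n}\int_{D''}(X_{n-1})_-\,\dd A.
\]
For $z\in D''$, Proposition \ref{coarse} gives
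\[
\EE(X_{n-1}(z))_-\le\EE\,\ee^{X_{n-1}(z)}-\EE X_{n-1}(z)\le C_\ell.
\]
Markov's inequality and \eqref{E0} now yield, for $y>C_\ell$,
\[
\limsup_{N\to\infty}\PP\Big(\sup_{D_N}\Psi_N\le m_N-y\Big)\le(1-p)^{c\delta^264^\ell}+\frac{C_\ell}{y-C_\ell}.
\]
Let $y\to\infty$ and then $\ell\to\infty$. This proves Theorem \ref{thm2}(b). \qed

\appendix
\section{Proof of Lemma \ref{ballot}}\label{app}

By the Berry-Esseen theorem, for all $h\in\mathbb R$ and $u\ge0$,
\begin{equation}\label{anti}
\PP(S_{i'}-S_i\in[h,h+u])\le C(1+u)/\sqrt{i'-i}.
\end{equation}

{\bf A one-sided bound.} Let $\tau$ be the first $i\ge1$ with $S_i+\zeta_i<-x-i^{1/4}$, and let $p_m:=\PP(\tau>m)$. We claim that
\begin{equation}\label{oneside}
p_m\le C(1+x)/\sqrt m.
\end{equation}
Put $\sigma:=\min(\tau,m)$ and $U:=\max_i(|\xi_i|+|\zeta_i|-i^{1/4})_+$. Then $\EE U\le C$ and $S_\sigma\ge-x-3\sigma^{1/4}-2U$. Optional stopping gives $\EE S_\sigma=0$, so
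\[
\EE(S_\sigma)_+\le x+C+3\EE\sigma^{1/4},\qquad\EE\sigma^{1/4}\le1+\sum_{i<m}i^{-3/4}p_i.
\]
Fix a small $\epsilon>0$. If $\epsilon\sqrt m<x+2m^{1/4}+1$, then \eqref{oneside} is trivial. Otherwise, on $\{\tau>m\}$ one of the following holds: $S_m\ge\epsilon\sqrt m$, or $|\zeta_m|>m^{1/4}$, or $|S_m|\le\epsilon\sqrt m$. In the third case apply \eqref{anti} to the second half of the walk. We obtain
\[
p_m\le\frac{\EE(S_\sigma)_+}{\epsilon\sqrt m}+C\ee^{-cm^{1/4}}+C\epsilon\,p_{\lfloor m/2\rfloor}.
\]
Let $q_m:=\max_{i\le m}\sqrt i\,p_i/(1+x)$. For small $\epsilon$ it follows that
\[
q_m\le\tfrac12q_m+C\Big(1+\sum_{i<m}i^{-5/4}q_i\Big).
\]
Gronwall's inequality proves \eqref{oneside}.

{\bf Part (a).} Replacing $\zeta_1$ by $|\xi_1|$, we may impose the barrier at $i=1$ as well. Let $m:=\lfloor n/3\rfloor$, which we may assume positive. By \eqref{oneside}, the first $m$ pairs contribute a factor $C(1+x)/\sqrt n$.

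For the last $m$ indices, the event implies
\[
S_i+\zeta_i-S_n\ge-(x+h+1)-(n+1-i)^{1/4}.
\]
This is an event of the same form for the pairs $(-\xi_i,\xi_i+\zeta_i)$ in reverse order. It contributes $C(1+x+h)/\sqrt n$. Given both groups, the sum of the middle steps must lie in a prescribed unit interval, which contributes $C/\sqrt n$ by \eqref{anti}.

{\bf Part (b).} Now let $\tau$ be the first $i$ with $S_i<2i^{1/4}-K$, where $K\ge1$, and let $\sigma:=\min(\tau,m)$ with $m=\lfloor n/3\rfloor$. By \eqref{oneside}, $\PP(\tau>i)\le CK/\sqrt i$. Hence
\[
\EE\sigma^{1/4}\le C\sqrt K,\qquad\EE S_\sigma^2\le C\EE\sigma\le CK\sqrt m.
\]
For a large fixed $K$, optional stopping gives
\[
\EE[S_m+K;\,\tau>m]\ge K-2\EE\sigma^{1/4}\ge K/2.
\]
For large $m$, the event $S_m<\epsilon\sqrt m$ contributes at most $C\epsilon K$ to the left side. So does $S_m>\sqrt m/\epsilon$, by the bound on $\EE S_\sigma^2$. Thus, for a small fixed $\epsilon$,
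\[
\PP\big(\tau>m,\ \epsilon\sqrt m\le S_m\le\sqrt m/\epsilon\big)\ge c/\sqrt n.
\]
The same holds for the independent reversed walk $S_i':=S_{n-i}-S_n$, $i\le m$. Condition on both events and put $b:=S_m'$. It suffices to show that, with probability at least $c/\sqrt n$, the walk stays above $\epsilon\sqrt m/2$ on $[m,n-m]$ and $|S_{n-m}-b|\le K'$, for a constant $K'$. Indeed, $S_n=S_{n-m}-b$.

Let $s:=\lfloor\alpha m\rfloor$ for a small $\alpha>0$. By the invariance principle, with probability at least $c(\alpha)>0$ the walk stays above $\epsilon\sqrt m/2$ until time $n-m-s$ and is then within $\sqrt s$ of $b$. By the Berry-Esseen theorem, the last $s$ steps bring it within $K'$ of $b$ with probability at least $c_1/\sqrt s$. Here $K'$ and $c_1$ do not depend on $\alpha$.

Suppose that the walk ends within $K'$ of $b$ but drops below $\epsilon\sqrt m/2$ during these $s$ steps. Then it oscillates by at least $\epsilon\sqrt m/4$ in one half of them. Apply Kolmogorov's inequality to that half and \eqref{anti} to the other. The probability is at most $CK'\alpha/(\epsilon^2\sqrt s)$, which is less than $c_1/(2\sqrt s)$ for small $\alpha$. \qed

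\end{document}
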